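# The log-barrier can be accelerated, and the optimal rate is $T^{-3/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimension-free oracle complexity of minimizing a convex function that is $L$-smooth relative to the logarithmic barrier $h(x)=-\sum_i\log x_i$. The best known guarantee after $T$ gradient evaluations was $O(LD/T)$, where $D$ is the initial Bregman distance. We give an algorithm with error $O(LD/T^{3/2})$ and prove a matching lower bound for all randomized algorithms. More generally, for the barrier with Hessian $\operatorname{diag}(x_i^{-\beta})$, $\beta>1$, the optimal rate is $\Theta(LD/T^{2-1/\beta})$. For sums of powers of norms, including the layerwise polynomial kernels used for neural networks, we obtain the full rate $O(LD/T^2)$.

## 1. Introduction

A differentiable function $f$ is *$L$-smooth relative to* a convex kernel $h$ if $Lh-f$ is convex. For differentiable $g$ write $D_g(u,x)=g(u)-g(x)-\langle\nabla g(x),u-x\rangle$, and put $D=D_h$.

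Relative smoothness is the basis of Bregman gradient methods. Poisson inverse problems [2] and D-optimal design [3] are smooth relative to the log-barrier, also called Burg's entropy. Ding, Li and Toh [1] use polynomial kernels for neural networks. They add momentum, which relaxes their batch-size requirement but does not change their rate.

Whether momentum can improve the rate under relative smoothness alone was asked in [2, 3]. For the log-barrier, the question has remained open even with convex objectives and exact gradients. That is the setting of this paper.

### Previous results

- The Bregman proximal gradient method has error at most $LD(u,x^\circ)/T$ against any comparator $u$, where $x^\circ$ is the starting point [2, 3, 4].
- Dragomir, Taylor, d'Aspremont and Bolte [4] proved that $1/T$ is optimal for Bregman methods when the kernel is chosen adversarially.
- Aguirre and Ostrovskii [5] proved an $\Omega(L/T)$ lower bound for deterministic methods with the Shannon entropy on the simplex. They identify the log-barrier as the most notable remaining open case.
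- Hanzely, Richtárik and Xiao [6] accelerate under a uniform triangle-scaling condition, which gives no improvement for the log-barrier. The adaptive methods of [6, 7, 8] have $T^{-2}$ bounds with additional factors that depend on the instance or the trajectory.

To my knowledge, no bound $o(1/T)\cdot LD$ was known for the log-barrier, and neither was any lower bound excluding $LD/T^2$.

### New results

Fix $\beta>1$ and let $\Omega=(0,\infty)^n$. Put
$$r(t)=\frac{t^{1-\beta}}{\beta-1},\qquad \varphi'=-r,\qquad h(x)=\sum_{i=1}^n\varphi(x_i),\qquad \gamma=2-\frac1\beta .$$
Thus $\varphi''(t)=t^{-\beta}$. The log-barrier is $\beta=2$, with $\gamma=3/2$. The range $1<\beta<2$ gives the Tsallis entropies.

Let $\mathcal F_L$ be the class of convex differentiable $f:\Omega\to\mathbb R$ with $Lh-f$ convex. An oracle call returns $f(x)$ and $\nabla f(x)$ at a point of $\Omega$. Outside Theorem 3 and its proof, $\lesssim$ and $O(\cdot)$ hide constants depending **only on $\beta$**.

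**Theorem 1 (acceleration).** Let $f\in\mathcal F_L$, let $\psi$ be a known closed convex function, and put $F=f+\psi$. Let $R>0$ be arbitrary, let $X=\operatorname{dom}\psi\cap(0,R]^n$, and let $x^\circ\in X$.

(a) For every $T\ge1$, a deterministic algorithm makes $T+3$ oracle calls and returns $\hat x\in X$ with
$$F(\hat x)-F(u)\lesssim \frac{L\,D(u,x^\circ)}{T^{\gamma}}\qquad\text{for all }u\in X .$$

(b) Suppose also that $f-\mu h$ is convex for a known $\mu>0$, and that $x^*$ minimizes $F$ on $X$. Then error $\varepsilon$ is reached in
$$O\Big((L/\mu)^{1/\gamma}\log\big(2+LD(x^*,x^\circ)/\varepsilon\big)\Big)$$
oracle calls.

The bounds do not depend on $R$, so the box can be as large as desired. The algorithm stores $O(n)$ numbers. Each step minimizes $\psi$ plus an explicit separable function, and this subproblem is convex.

**Theorem 2 (optimality).** For every $T\ge1$ there is $n=O(T^{3-1/\beta}\log(T+1))$ with the following property, where $x^\circ=2\cdot\mathbf 1$. Consider any randomized algorithm that makes $T$ oracle calls anywhere in $\Omega$ and returns $\hat x\in\Omega$. There is $f\in\mathcal F_L$ with a minimizer $x^*\in\Omega$, satisfying $\sum_i x_i^*=2n$, such that with probability at least $9/10$,
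$$f(\hat x)-f(x^*)\gtrsim \frac{Ln}{T^\gamma}\gtrsim\frac{L\,D(x^*,x^\circ)}{T^{\gamma}} .$$

**Theorem 3 (polynomial kernels).** On $\mathbb R^n$, let $h(x)=\sum_l\|B_lx\|_2^{p_l}$ be a finite sum with $p_l\in\{2\}\cup[3,p]$ and $\bigcap_l\ker B_l=\{0\}$. Let $f$ be convex and $L$-smooth relative to $h$. Let $\psi$ be closed and convex, $F=f+\psi$, and $x^\circ\in\operatorname{dom}\psi$. An algorithm with $O(T)$ oracle calls returns $\hat x$ with
$$F(\hat x)-F(u)\le C_p\,\frac{L\,D(u,x^\circ)}{T^2}\qquad\text{for all }u,$$
where $C_p$ depends only on $p$.

Theorem 3 covers separable quartic kernels and the layerwise kernel of [1], with no dependence on the number of layers.

**Example.** Take the log-barrier on the simplex, start at the barycenter, and let $\Delta_0=F(x^\circ)-\inf F\ge\varepsilon$. For $y\in X$, the point $u=(1-t)y+tx^\circ$ has $D(u,x^\circ)\le n\log(1/t)$. With $t=\varepsilon/(2\Delta_0)$, Theorem 1 gives error $\varepsilon$ in
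$$O\Big(1+\Big(\frac{Ln}{\varepsilon}\log\frac{2\Delta_0}{\varepsilon}\Big)^{2/3}\Big)$$
calls, even if the solution is on the boundary. For D-optimal design, where $L=1$, this is the $2/3$ power of the bound in [3]. The class $\mathcal F_L$ is scale invariant when $\beta=2$. Hence Theorem 2 shows that, in high dimension, the bound is optimal over $\mathcal F_L$ up to the logarithm.

### The idea

The algorithm queries gradients at running averages and uses the last gradient to predict the next, as in [9, 10]. Take $\beta=2$ and consider one coordinate, with current value $w$, comparator value $u$ and prediction error $\delta$.

Smoothness between consecutive iterates supplies a reserve of order $Tw^2\delta^2$. Smoothness *at the comparator* supplies a second reserve of order $u^2\delta^2$. Their sum is of order $(u+\sqrt T w)^2\delta^2$. This pays for a unit step in the geometry of the shifted barrier $h(\cdot+\sqrt Tw)$, whose divergence from the current point is smaller by a factor $\sqrt T$.

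To use a reserve located at the unknown point $u$, we add a second-order correction, a device from online learning [11]. To control large $\delta$, we replace tangent planes by stronger, nonlinear minorants.

## 2. Five lemmas

By scaling, assume $L=1$ from now on. Operations on vectors are coordinatewise. Write
$$\ell_x(u)=f(x)+\langle\nabla f(x),u-x\rangle,\qquad d(u,v)=\int_v^u(u-t)\,t^{-\beta}dt,$$
so that $D(u,v)=\sum_i d(u_i,v_i)$.

For $x,u,v\in\Omega$ we have $\ell_x(v)\le f(v)\le\ell_u(v)+D(v,u)$. Optimizing over $v$ gives the Bregman cocoercivity inequality (cf. [12]):
$$f(u)-\ell_x(u)\ge\sum_i\sup_{v>0}\big[(\partial_if(x)-\partial_if(u))(v-u_i)-d(v,u_i)\big].\tag{1}$$
Each supremum is nonnegative, hence finite. Since $d(v,t)/v\to r(t)$ as $v\to\infty$, it follows that
$$\partial_if(x)-\partial_if(u)\le r(u_i)\qquad\text{for all }x,u\in\Omega.\tag{2}$$

**Lemma 1.** If $|\delta|\le\max(3,2^{\beta-1})\,r(t)$, then $\sup_{v>0}[\delta(v-t)-d(v,t)]\gtrsim t^\beta\delta^2$.

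*Proof.* Take $v=t+\epsilon\delta t^\beta$. For small $\epsilon=\epsilon(\beta)$ we have $|v-t|\le t/2$, so $d(v,t)\le2^{\beta-1}\epsilon^2t^\beta\delta^2$. The bracket is at least $(\epsilon-2^{\beta-1}\epsilon^2)t^\beta\delta^2$. ∎

### Nonlinear minorants

Using one oracle call, define
$$c=\nabla f(R\mathbf 1)+r(R)\mathbf 1,\qquad s(x)=c-\nabla f(x).$$
By (2),
$$0\le s_i(x)\le 2r(x_i)\qquad\text{for }x\in(0,R]^n.\tag{3}$$
Put $\rho=3r$ and
$$m_x(u)=\ell_x(u)+\sum_i\int_0^{u_i}\big(s_i(x)-\rho(t)\big)_+dt .$$
The function $m_x$ is separable, convex and $C^1$, and $m_x\ge \ell_x$. Also $3h-m_x$ is convex, and
$$\partial_im_x(u)=c_i-\min\big(s_i(x),\rho(u_i)\big).\tag{4}$$

We need a smoothed version of this minimum. For $s\ge0$ and $t>0$, let
$$S(s,t)=\begin{cases}s,&s\le\rho(t),\\ 2\rho(t)-\rho(t)^2/s,&s>\rho(t).\end{cases}$$

**Lemma 2.** For $x,u\in(0,R]^n$,
$$f(u)-m_x(u)\gtrsim\sum_iu_i^\beta\big(S(s_i(x),u_i)-s_i(u)\big)^2 .$$

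*Proof.* Fix a coordinate. Write $s=s_i(x)$, $\sigma=s_i(u)$, and $u$ for $u_i$. By (1), it suffices to find $v>0$ with
$$g(v):=(\sigma-s)(v-u)-d(v,u)-\int_0^u(s-\rho)_+\ \gtrsim\ u^\beta\big(S(s,u)-\sigma\big)^2 .$$

If $s\le\rho(u)$, the integral vanishes and $|\sigma-s|\le3r(u)$, so Lemma 1 applies.

If $s>\rho(u)$, choose $v$ with $2r(v)=s$. Then $v\le(2/3)^{1/(\beta-1)}u$, and $(s-\rho)_+$ vanishes on $(0,v]$. Since $d(v,u)=\int_v^u(r(t)-r(u))\,dt$,
$$g(v)=\int_v^u\big[\min(s,3r(t))-\sigma-r(t)+r(u)\big]dt .$$
On $[v,u]$ we have
$$\min(s,3r(t))\ge\max(2r(t),3r(u))\ge r(t)+\tfrac32r(u).$$
By (3) the integrand is at least $r(u)/2$. Thus $g(v)\gtrsim u\,r(u)\gtrsim u^\beta r(u)^2$. Finally, $|S(s,u)-\sigma|\le6r(u)$. ∎

Fix $\kappa=\kappa(\beta)>0$ that serves as the implied constant in both Lemmas 1 and 2.

**Lemma 3.** There is $\lambda=\lambda(\beta)\in(0,\kappa/(3\cdot4^\beta)]$ such that, for all $s,s'\ge0$, the function
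$$t\mapsto\lambda t^\beta\big(S(s,t)-S(s',t)\big)^2+\frac14\int_0^t\big[(s-\rho)_++(s'-\rho)_+\big]$$
is convex on $(0,\infty)$.

*Proof.* Where $s>\rho(t)$,
$$\partial_tS=2\rho'(1-\rho/s),\qquad \partial_t^2S=2\rho''(1-\rho/s)-2\rho'^2/s .$$
Both derivatives vanish where $s<\rho(t)$. So $S(s,\cdot)$ is $C^1$ and piecewise $C^2$. Moreover $|\partial_t^jS|\lesssim t^{1-\beta-j}$ for $j=0,1,2$, uniformly in $s$.

Where $\max(s,s')<\rho(t)$, the function equals $\lambda(s-s')^2t^\beta$, which is convex. Where $\max(s,s')>\rho(t)$, the integral term has second derivative at least $\frac34t^{-\beta}$. The first term has second derivative $O(\lambda t^{-\beta})$. Choose $\lambda$ small. ∎

### The shifted barrier

**Lemma 4.** There is $K=K(\beta)$ with the following property. Let $s,s'\ge0$ and $e(t)=|\min(s,\rho(t))-\min(s',\rho(t))|$. Then for all $u,z,b>0$,
$$\Big|\int_z^ue\Big|\le K\,d(u+b,z+b)+\lambda u^\beta\big(S(s,u)-S(s',u)\big)^2+\lambda b^\beta(s-s')^2 .$$

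*Proof.* Put $\delta=|s-s'|$. We have $e\le\min(\delta,\rho)$ and $|e(t)-e(t')|\le|\rho(t)-\rho(t')|$. Also $e(u)\le|S(s,u)-S(s',u)|$, because $S(\cdot,u)-\min(\cdot,\rho(u))$ is nondecreasing.

Let $p=\min(u,z)$, $q=\max(u,z)$, $P=p+b$, $Q=q+b$, and $\bar d=d(u+b,z+b)$.

*Case 1: $Q\le2P$.* Here $(q-p)^2\lesssim P^\beta\bar d$. If $p\le b$, then $P\le 2b$, and the claim follows from
$$\int_p^qe\le\delta(q-p)\le\lambda b^\beta\delta^2+\frac{(q-p)^2}{4\lambda b^\beta}.$$
If $p>b$, then $P\le2p$, and the claim follows from
$$\int_p^qe\le e(u)(q-p)+\frac{3(q-p)^2}{p^\beta}\le\lambda u^\beta e(u)^2+\Big(3+\frac1{4\lambda}\Big)\frac{(q-p)^2}{p^\beta}.$$

*Case 2: $Q>2P$.* Since $t^{-\beta}$ decreases, $d(Q,P)\ge d(P,Q)$. Hence
$$\bar d\ge\int_P^Q(t-P)t^{-\beta}dt\ge\frac13\int_{3P/2}^Qt^{1-\beta}dt\gtrsim\int_P^Qt^{1-\beta}dt\gtrsim P^{2-\beta}.$$
For $t\ge b$ we have $e(t)\le\rho(t)\lesssim(t+b)^{1-\beta}$. So the part of $[p,q]$ above $b$ contributes $O(\bar d)$.

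If the part below $b$ is nonempty, then $b\le P\le2b$. That part contributes at most
$$\delta b\le\lambda b^\beta\delta^2+\frac{b^{2-\beta}}{4\lambda}\le\lambda b^\beta\delta^2+O(\bar d).\qquad∎$$

Let $d_+(u,w)=d(u,w)$ for $w<u$, and $d_+(u,w)=0$ otherwise. Its derivative in $w$ is $-(u-w)_+w^{-\beta}$, which is nondecreasing. Therefore
$$D_+(u,w):=\sum_id_+(u_i,w_i)\quad\text{is convex in }w,\qquad\text{and}\qquad D_+\le D.\tag{5}$$

**Lemma 5.** Let $H\ge1$, $u,w,z>0$ and $q=\min(w,z)$. Then
$$d(u+Hw,\,q+Hw)\lesssim H^{1-\beta}\big[d(u,z)+d_+(u,w)\big].$$

*Proof.* The left side is at most $\int_q^u(u-t)(t+Hq)^{-\beta}dt$.

If $u\le2q$, then $(t+Hq)^{-\beta}\le(2/H)^\beta t^{-\beta}$ on the interval of integration. If $u>2q$, the integral is at most $u\,r(Hq)=H^{1-\beta}u\,r(q)$, while
$$d(u,q)\ge\int_q^{3q/2}(u-t)t^{-\beta}dt\gtrsim u\,r(q).$$
In both cases the left side is $O(H^{1-\beta}d(u,q))$.

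If $q=w\le u$, then $d(u,q)=d_+(u,w)$. Otherwise $q=z$ or $u<q<z$, and then $d(u,q)\le d(u,z)$. ∎

## 3. The algorithm and the proof of Theorem 1

Suppose $\psi-\mu h$ is convex on $X$, where $\mu\ge0$. For part (a), take $\mu=0$. Abbreviate $m_k=m_{x_k}$ and $s_k=s(x_k)$.

**Initialization.** Put $\alpha=T^{-1/\beta}$, $a_0=A_0=\alpha$, and
$$x_0=z_0=\arg\min_X\{\ell_{x^\circ}+\psi+D(\cdot,x^\circ)\},\qquad Q_0=2D(\cdot,x_0).$$

**Iteration $k=1,\dots,T$.** Let $N$ be the largest power of two with $N\le k$. Put
$$a_k=\alpha N,\qquad A_k=A_{k-1}+a_k,\qquad \tau_k=1+\mu(A_k-A_0),\qquad b_k=N^{1/\beta}x_{N-1},$$
$$V_k(u)=\begin{cases}Ka_k\,D\big(u+b_k,\ \min(x_{k-1},z_{k-1})+b_k\big),&k=N,\\0,&k\ne N.\end{cases}$$
With $\Theta_k=Q_{k-1}+V_k+a_k(m_{k-1}+\psi)$, compute
$$z_k=\arg\min_X\Theta_k,\qquad x_k=\frac{A_{k-1}x_{k-1}+a_kz_k}{A_k}.$$
Call the oracle at $x_k$ and define
$$\begin{aligned}
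E_k&=m_k-m_{k-1},\\
G_k&=\tau_kh+Ka_k\,h(\cdot+b_k)+\tfrac54a_km_{k-1},\\
P_k(u)&=\lambda\sum_i\Big[u_i^\beta\big(S(s_{k,i},u_i)-S(s_{k-1,i},u_i)\big)^2+b_{k,i}^\beta(s_{k,i}-s_{k-1,i})^2\Big],\\
Q_k(u)&=D_{G_k}(u,z_k)+a_k\big[E_k(u)-E_k(z_k)+P_k(u)\big].
\end{aligned}$$

**Output.** Return the point $\hat x\in\{x_0,\dots,x_T\}$ with the least value of $F$.

The oracle is called at $R\mathbf 1$, at $x^\circ$, and at $x_0,\dots,x_T$.

**Proposition 6.** If $u\in X$ satisfies $F(u)\le F(\hat x)$, then
$$F(x_T)-F(u)+\mu D(u,z_T)\lesssim T^{-\gamma}D(u,x^\circ).$$

*Proof.* We use the standard three-point inequality. If $G$ is differentiable, $\Theta-G$ is convex, and $z$ minimizes $\Theta$ on $X$, then $\Theta(u)\ge\Theta(z)+D_G(u,z)$ for all $u\in X$.

**Step 1: $\Theta_k-G_k$ is convex.** For $k\ge2$, up to an affine function it equals
$$\begin{aligned}
&a_k(\psi-\mu h)+\big[Ka_{k-1}h(\cdot+b_{k-1})+V_k-Ka_kh(\cdot+b_k)\big]\\
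&\quad+a_{k-1}\big[\tfrac14(m_{k-2}+m_{k-1})+P_{k-1}\big]+\tfrac14(3a_{k-1}-a_k)\,m_{k-1}.
\end{aligned}$$
The first bracket is zero if $k\neq N$. If $k=N$, it is $Ka_{k-1}h(\cdot+b_{k-1})$ plus an affine function. The second bracket is convex by Lemma 3. The last term is convex because $a_k\le2a_{k-1}$.

For $k=1$, up to an affine function the difference is $\alpha(\psi-\mu h)+h-\frac\alpha4m_0$. This is convex because $\alpha\le1$.

In particular, each subproblem minimizes $h$ plus a convex function over a bounded set. Its lower semicontinuous extension has a minimizer, and no coordinate of that minimizer vanishes because $\varphi'(0+)=-\infty$. So the iterates are well defined and lie in $X$.

**Step 2: $Q_k$ controls the distance.** By (4) and Lemma 4,
$$|E_k(u)-E_k(z_k)|\le K\,D(u+b_k,z_k+b_k)+P_k(u).$$
Since $m_{k-1}$ is convex, it follows that
$$Q_k(u)\ge\tau_kD(u,z_k)\ge0\qquad\text{for every }u\in\Omega.\tag{6}$$
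This also holds for $k=0$, with $\tau_0=1$.

**Step 3: paying for $P_k$.** Put $\Gamma_k=f(u)-m_k(u)$, which is nonnegative by Lemma 2. We claim that
$$a_kP_k(u)\le\tfrac14a_k(\Gamma_k+\Gamma_{k-1})+A_{k-1}D_f(x_{k-1},x_k).\tag{7}$$

Apply Lemma 2 at $x_k$ and at $x_{k-1}$. It shows that the first sum in $P_k(u)$ is at most $(2\lambda/\kappa)(\Gamma_k+\Gamma_{k-1})$, and $2\lambda/\kappa\le1/4$.

For the second sum, note that $A_{N-1}=\alpha(N^2+2)/3$. Hence $a_k\le A_{k-1}$ and $A_k\le4A_{N-1}$. Since all $z_j$ are positive,
$$x_k\ge x_{k-1}/2,\qquad x_{k-1}\ge x_{N-1}/4 .$$
By (2), $|s_{k,i}-s_{k-1,i}|\le2^{\beta-1}r(x_{k-1,i})$. So (1) and Lemma 1 give
$$D_f(x_{k-1},x_k)\ge\kappa\sum_ix_{k-1,i}^\beta(s_{k,i}-s_{k-1,i})^2 .$$
Finally,
$$\lambda a_kb_{k,i}^\beta=\lambda\alpha N^2x_{N-1,i}^\beta\le3\cdot4^\beta\lambda A_{k-1}x_{k-1,i}^\beta\le\kappa A_{k-1}x_{k-1,i}^\beta .$$
This proves (7).

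**Step 4: one iteration.** By Step 1, the three-point inequality and $Q_{k-1},V_k\ge0$,
$$\Theta_k(u)\ge a_k(m_{k-1}+\psi)(z_k)+D_{G_k}(u,z_k).$$
Adding $a_k(E_k+P_k)(u)$ to both sides gives
$$Q_{k-1}(u)+V_k(u)+a_k\big(F(u)-\Gamma_k+P_k(u)\big)\ge a_k(m_k+\psi)(z_k)+Q_k(u).\tag{8}$$
We have $A_kf(x_k)=A_{k-1}\ell_{x_k}(x_{k-1})+a_k\ell_{x_k}(z_k)$. Using $m_k\ge\ell_{x_k}$ and the convexity of $\psi$,
$$a_k(m_k+\psi)(z_k)\ge A_kF(x_k)-A_{k-1}F(x_{k-1})+A_{k-1}D_f(x_{k-1},x_k).\tag{9}$$
Define
$$\Phi_k=A_k\big(F(x_k)-F(u)\big)+Q_k(u)+\tfrac12a_k\Gamma_k .$$
Combining (7), (8), (9) and $a_k\le2a_{k-1}$ yields
$$\Phi_k\le\Phi_{k-1}+V_k(u).\tag{10}$$

**Step 5: the cost of the shifted barriers.** Let $\Phi_k^*=\max_{j\le k}\Phi_j$. By the hypothesis on $u$ and (6), $D(u,z_j)\le\Phi_j$ for all $j$. The point $x_k$ is a convex combination of $z_0,\dots,z_k$, so (5) gives $D_+(u,x_k)\le\Phi_k^*$.

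For a power of two $N$, Lemma 5 with $H=N^{1/\beta}$ now gives
$$V_N(u)\lesssim\alpha N\cdot N^{(1-\beta)/\beta}\,\Phi^*_{N-1}=(N/T)^{1/\beta}\,\Phi^*_{N-1}.$$
By (10), for some $C=C(\beta)$,
$$\Phi_T^*\le\Phi_0\prod_{2^j\le T}\Big(1+C\,(2^j/T)^{1/\beta}\Big)\lesssim\Phi_0 .$$

The three-point inequality and relative smoothness, applied to the initialization, give
$$F(x_0)-F(u)+D(u,x_0)\le D(u,x^\circ).$$
Also $\Gamma_0\le D_f(u,x_0)\le D(u,x_0)$. Hence $\Phi_0\le3D(u,x^\circ)$.

The proposition follows from (6) and $A_T-A_0\ge\alpha T^2/4=T^\gamma/4$. ∎

*Proof of Theorem 1.* Part (a) is trivial if $F(u)>F(\hat x)$. Otherwise it follows from Proposition 6.

For (b), replace $(f,\psi)$ by $(f-\mu h,\ \psi+\mu h)$. With $u=x^*$ and a suitable $T=O(\mu^{-1/\gamma})$, Proposition 6 gives $D(x^*,z_T)\le\frac12D(x^*,x^\circ)$. Restart from $z_T$, and repeat until this distance is at most $\varepsilon$. One further initialization step has error at most $\varepsilon$. ∎

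## 4. Proof of Theorem 2

As in [13, 5], we smooth a maximum of affine functions with decreasing offsets. Two changes are needed.

First, the envelope in [5] relies on joint convexity of $D$, which fails for $\beta>1$. We use a Bregman version of the proximal hull instead.

Second, a randomized algorithm could expose many pieces at once by making a few random coordinates large. We prevent this by letting each hidden block act only through its smallest half.

### Smoothing

Let $\nu=r^{-1}$. Then $\nu'=-\nu^\beta$, and the conjugate of $\varphi$ satisfies $(\varphi^*)'(-\xi)=\nu(\xi)$ for $\xi>0$.

Fix a scalar $s>0$. Let $\mathcal A$ be a finite set of affine functions $\ell(x)=\langle g_\ell,x\rangle+c_\ell$ with $\|g_\ell\|_\infty\le s$, one of which has gradient $s\mathbf 1$. Define
$$f_{\mathcal A}(x)=\inf_{\xi\in(s,\infty)^n}\ \max_{\ell\in\mathcal A}\ \big\{h(x)+\langle\xi,x\rangle+h^*(g_\ell-\xi)+c_\ell\big\}.\tag{11}$$

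**Lemma 7.** We have $f_{\mathcal A}\ge\max_{\ell\in\mathcal A}\ell$ and $f_{\mathcal A}\in\mathcal F_1$.

*Proof.* The inequality is Fenchel's. The function $h-f_{\mathcal A}$ is a supremum of affine functions, so it is convex.

By Sion's minimax theorem, $f_{\mathcal A}=\sup_\pi f_\pi$. Here $\pi$ ranges over probability vectors on $\mathcal A$, and $f_\pi$ is (11) with the maximum replaced by the $\pi$-average. Since $f_\pi(x)$ is finite and concave in $\pi$, we may restrict to strictly positive $\pi$.

For such $\pi$, the function $f_\pi$ is a constant plus a sum of univariate functions
$$\chi(t)=\varphi(t)+\inf_{\xi>s}\Big[\xi t+\sum_\ell\pi_\ell\,\varphi^*(g_{\ell,i}-\xi)\Big].$$
Put $v_\ell=\nu(\xi-g_{\ell,i})$. As $\xi$ runs over $(s,\infty)$, the sum $\sum_\ell\pi_\ell v_\ell$ decreases from $\infty$ to $0$. So the infimum is attained at the unique $\xi(t)$ with $\sum_\ell\pi_\ell v_\ell=t$.

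Then $\chi'=\varphi'+\xi$. Implicit differentiation and Jensen's inequality give
$$\chi''(t)=t^{-\beta}-\Big(\sum_\ell\pi_\ell v_\ell^\beta\Big)^{-1}\ge0 .$$
Thus $f_{\mathcal A}$ is convex. It is differentiable because $f_{\mathcal A}$ and $h-f_{\mathcal A}$ are convex and their sum is differentiable. ∎

We record two facts about (11).

**(i)** The expression in braces equals $D(x,\nu(\xi))+W_\ell(\xi)$, where
$$W_\ell(\xi)=c_\ell+\sum_i\int_0^{g_{\ell,i}}\nu(\xi_i-t)\,dt .$$
By the mean value theorem, $W_\ell(\xi)=\ell(v)$ for some $v\in\Omega$ with $\|r(v)-\xi\|_\infty\le s$.

**(ii)** The infimum may be restricted to $\|\xi-r(x)\|_\infty\le s$. Indeed, each expression in braces is separable and convex in $\xi$, with $i$-th derivative $x_i-\nu(\xi_i-g_{\ell,i})$. Clipping $\xi_i$ to $[r(x_i)-s,\ r(x_i)+s]$ therefore increases none of them, and it preserves $\xi_i>s$.

### The hard instance

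Let $J=T+1$, and put
$$H=\lceil C_1J^{1/\beta}\rceil,\qquad s=r(H)-r(2H),\qquad\eta=2\cdot22^\beta s .$$
Since $s\asymp H^{1-\beta}$, a large enough $C_1=C_1(\beta)$ ensures
$$\eta<1,\qquad H\ge16J\eta+88.\tag{12}$$
Let $M$ be the least even integer with $M\ge441\,\eta^{-2}\log(20J^2)$, and let $n=MJH$. Then $n=O(J^{3-1/\beta}\log J)$.

Split the coordinates into $M$ groups of size $JH$. Independently for $j=1,\dots,J$, form a set $U_j$ by choosing one coordinate uniformly and independently from each group.

Let $\mathcal A_k$ consist of:

- the *wall* $\ s\sum_ix_i-5sn$;
- the constant *floor* $\ -sMH/4$;
- for each $j\le k$, the *level-$j$ pieces* $\ -2js\eta M-s\sum_{i\in I}x_i$, where $I\subset U_j$ and $|I|=M/2$.

Put $f_k=f_{\mathcal A_k}$ and $f=f_J$. Then $f\ge f_k$, and $f_k$ depends only on $U_1,\dots,U_k$.

**The minimizer.** Let $x_i^*=H$ on $\bigcup_jU_j$, a set of at most $n/H$ coordinates. Give all other coordinates the common value in $[1,2]$ that makes $\sum_ix_i^*=2n$. Then
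$$D(x^*,x^\circ)\le (n/H)\,H\,r(2)+n\,d(1,2)\lesssim n.\tag{13}$$

Take $\xi=r(x^*)$ in (11). For $t\le H$ we have $r(t/2)-r(t)\ge r(t)-r(2t)\ge s$. So the points $v$ in (i) satisfy $x^*/2\le v\le2x^*$.

The wall therefore has $W_\ell\le-sn\le -sMH/4$, and every other piece has $W_\ell\le-sMH/4$. Since $f$ is at least the floor,
$$f(x^*)=\min f=-sMH/4.\tag{14}$$

**Lemma 8.** Fix $x\in\Omega$, $1\le k\le J$, and $U_1,\dots,U_{k-1}$. With probability at least $1-1/(10J)$ over $U_k,\dots,U_J$,
$$f(x)=f_k(x)\ge-sMH/8\qquad\text{and}\qquad\nabla f(x)=\nabla f_k(x).$$

*Proof.* Since $f\ge f_k$, equality of the values implies equality of the gradients.

By (i) and (ii), we need only consider $\xi$ for which each $W_\ell(\xi)$ equals $\ell(v)$ for some $v$ with $\|r(v)-r(x)\|_\infty\le2s$. Let $\bar x=\min(x,21)$. The function $\min(\nu,22)$ is $22^\beta$-Lipschitz and $\eta<1$, so
$$v_i\ge\bar x_i-\eta\ \text{ for all }i,\qquad v_i\le x_i+\eta\ \text{ whenever }x_i\le21.\tag{15}$$

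*Case 1: more than $n/4$ coordinates of $x$ exceed $21$.* The wall has $W_\ell\ge20sn/4-5sn=0$. Every other piece has $W_\ell\le0$. So $f(x)=f_k(x)\ge0$.

*Case 2: at most $n/4$ coordinates exceed $21$.* Let $Y_j$ be the sum of the $M/2$ smallest numbers among $(\bar x_i)_{i\in U_j}$. Consider the event that

- at least $M/2$ indices $i\in U_k$ have $x_i\le21$, and
- $Y_j\ge Y_k-\eta M$ for all $j>k$.

By Hoeffding's inequality, the first condition fails with probability at most $e^{-M/8}$.

The variable $Y_k-Y_j$ has mean zero. It depends on $2M$ independent choices, each of which changes it by at most $21$. By McDiarmid's inequality, it exceeds $\eta M$ with probability at most $e^{-\eta^2M/441}$.

The total failure probability is thus at most $2Je^{-\eta^2M/441}\le1/(10J)$.

On this event, take the level-$k$ piece whose set $I$ indexes the smallest half of $(x_i)_{i\in U_k}$. By (15), it has
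$$W_\ell\ge w:=-2ks\eta M-sY_k-s\eta M/2 .$$
Every piece of level $j>k$ has
$$W_\ell\le-2js\eta M-sY_j+s\eta M/2\le w .$$
Hence $f(x)=f_k(x)\ge w$. By (12), $w\ge-sM(2J\eta+11)\ge-sMH/8$. ∎

### Completing the proof

Fix the random seed of the algorithm. Consider the run in which its $k$-th query is answered using $f_k$. Let $y_1,\dots,y_T$ be the queries in this run, and let $y_J$ be the output. Then $y_k$ depends only on $U_1,\dots,U_{k-1}$.

By Lemma 8 and a union bound, with probability at least $9/10$ its conclusion holds at $(y_k,k)$ for every $k\le J$. On that event, induction shows that this run coincides with the run on $f$. By (14),
$$f(\hat x)-f(x^*)\ge\frac{sMH}8=\frac{sn}{8J}\gtrsim\frac n{T^\gamma}.$$
Averaging over the seed gives one fixed choice of $U_1,\dots,U_J$ for which this holds with probability at least $9/10$. Together with (13), this proves Theorem 2. ∎

**The exponent in Theorem 1(b) is also optimal.** Add $\mu D(\cdot,x^\circ)$ to the hard instance. By (13), we can choose $\mu\asymp T^{-\gamma}$ so that $\mu D(x^*,x^\circ)\le sMH/16$ for every choice of the sets.

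The new minimizer $x_\mu$ has $D(x_\mu,x^\circ)\le D(x^*,x^\circ)$. With probability at least $9/10$, the error after $T$ calls is still at least $sMH/16$. So reducing the error below $\mu D(x_\mu,x^\circ)$ takes $\Omega((L/\mu)^{1/\gamma})$ calls.

## 5. Proof of Theorem 3

In this section constants depend only on $p$. Define
$$W(x)=\sum_l\|B_lx\|^{p_l-2}B_l^\top B_l,$$
with $0^0=1$. Each exponent $p_l-2$ is $0$ or at least $1$, so $W$ is convex in the semidefinite order. Writing $\|v\|_W^2=v^\top Wv$, we have
$$D(u,z)\asymp\|u-z\|^2_{W(u)+W(z)}.\tag{16}$$
To see this, note that the Hessian of $\|y\|^q$ lies between $q\|y\|^{q-2}I$ and $q(q-1)\|y\|^{q-2}I$. On a segment, the norm is at most its larger endpoint value. It is at least half that value on the quarter of the segment next to that endpoint. Taylor's integral formula, applied to each $l$, gives (16).

Let $\alpha=\alpha(p)>0$ be small. Put $A_k=\alpha k^3/T$, $a_k=A_k-A_{k-1}$ and $\theta_k=a_k/A_k\le3/k$. Starting from $x_0=z_0=x^\circ$ and $\Lambda_0=0$, iterate
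$$\begin{aligned}
y_k&=(1-\theta_k)x_{k-1}+\theta_kz_{k-1},\\
\Lambda_k&=\Lambda_{k-1}+W(z_{k-1})/T,\\
z_k&=\arg\min\big\{a_k(\ell_{y_k}+\psi)+D(\cdot,z_{k-1})+\|\cdot-z_{k-1}\|^2_{\Lambda_k}\big\},\\
x_k&=(1-\theta_k)x_{k-1}+\theta_kz_k .
\end{aligned}$$
The minimizer exists because $h$ is supercoercive. Return the best of $x_0,\dots,x_T$.

The weights $a_j$ increase, so convexity of $W$ gives
$$W(x_k)+W(y_k)\preceq\theta_k\big(2T\Lambda_k+W(z_{k-1})+W(z_k)\big).$$
Also $x_k-y_k=\theta_k(z_k-z_{k-1})$ and $A_k\theta_k^3\le27\alpha/T$. By (16), for $\alpha$ small enough,
$$A_kD(x_k,y_k)\le D(z_k,z_{k-1})+\|z_k-z_{k-1}\|^2_{\Lambda_k}.$$
Relative smoothness and convexity give
$$A_kF(x_k)\le A_{k-1}F(x_{k-1})+a_k(\ell_{y_k}+\psi)(z_k)+A_kD(x_k,y_k).$$

We may assume $F(u)\le F(x_k)$ for all $k$. Let
$$\Phi_k=A_k\big(F(x_k)-F(u)\big)+D(u,z_k)+\|u-z_k\|^2_{\Lambda_k}.$$
The two preceding inequalities, the three-point inequality and (16) yield
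$$\Phi_k\le\Phi_{k-1}+\tfrac1T\|u-z_{k-1}\|^2_{W(z_{k-1})}\le(1+C/T)\,\Phi_{k-1}.$$
Hence $\alpha T^2\big(F(x_T)-F(u)\big)\le\Phi_T\le e^CD(u,x^\circ)$. ∎

## 6. Scope

These are oracle-complexity results with exact subproblem solutions, and the constants have not been optimized. Theorem 1 uses relative smoothness on the whole orthant, which holds for Poisson inverse problems and D-optimal design. It makes one query, at $R\mathbf 1$, that may be infeasible.

The log-determinant kernel, stochastic gradients, and objectives defined only on the feasible set are not treated here.
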